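\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\kzxz}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4\end{smallmatrix}\right)}
\newcommand{\kabcd}{\kzxz{a}{b}{c}{d}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
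\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frake}{\mathfrak e}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sl}{\operatorname{SL}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\norm}{\operatorname{N}}

\begin{document}

\title{Values of automorphic Green's functions and an arithmetic Torelli theorem for Heegner divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}
We consider finitely many points of an orthogonal modular variety which lie on no Heegner divisor. We prove that a linear combination of these points annihilates all automorphic Green's functions, or the logarithmic norms of all Borcherds products, if and only if it annihilates the Siegel theta function. No Diophantine condition is imposed on the points. We deduce that an integral point is determined, up to finitely many possibilities, by its intersection numbers with the Heegner divisors outside an arbitrary finite set of primes. This strengthens the theorem of Shankar, Shankar, Tang and Tayou that these numbers do not all vanish.

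\section{Introduction}

The values of automorphic Green's functions at an algebraic point of a Shimura variety govern the primes at which the point acquires extra endomorphisms. It is natural to ask how much these primes remember about the point. For example, let $\varphi_m\in\Z[X,Y]$ be the modular polynomial whose zeros are the pairs of $j$-invariants linked by an isogeny of degree $m$. Let $j,j',j_0$ be integers such that no $\varphi_m(j,j_0)$ and no $\varphi_m(j',j_0)$ vanishes. Charles \cite{Ch} proved that infinitely many primes divide one of the numbers $\varphi_m(j,j_0)$. We shall see that, for any finite set of primes $S$,
\begin{equation}\label{eq:example}
\frac{\varphi_m(j,j_0)}{\varphi_m(j',j_0)}\ \text{ is an $S$-unit for all large $m$}\quad\Longrightarrow\quad j=j'.
\end{equation}

The purpose of this paper is to prove a theorem of this kind for the group $\Orth(n,2)$. Bruinier and K\"uhn \cite{BK} computed the integral of the Green's function of a Heegner divisor, with a view to arithmetic degrees and heights. That program was carried on in \cite{BBK}, \cite{Hoe} and \cite{HM}. Their formula shows that the mean value of the $m$-th Green's function exceeds the degree of the divisor by a factor of order $\log m$. Shankar, Shankar, Tang and Tayou \cite{SSTT} used this factor to prove that an integral point meets Heegner divisors at infinitely many primes, and Tayou \cite{Ta} treated points with bad reduction. But the mean value does not depend on the point, so it cancels when two points are compared. We study what is left after this cancellation, and show that it determines the theta function of the point.

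\bigskip

To state the results, let $(L,Q)$ be an even lattice of signature $(n,2)$ with dual $L'$, and put $\kappa=1+n/2$. (Our $Q$ is the negative of the quadratic form of \cite{BK}.) Let $\calD$ be the space of negative definite planes in $L\otimes\R$. For $z\in\calD$ we write
\[
Q=P_z-R_z,\qquad P_z(\lambda)=Q(\lambda_{z^\perp}),\qquad R_z(\lambda)=-Q(\lambda_z),
\]
where the subscripts denote orthogonal projections. For $\beta\in L'/L$ and positive $m\in Q(\beta)+\Z$, the Heegner divisor of index $(\beta,m)$ is the sum of the loci $R_z(\lambda)=0$ over the $\lambda\in\beta+L$ with $Q(\lambda)=m$. We call $z$ \emph{general} if it lies on no Heegner divisor. For $n\geq3$ let $G_{\beta,m}$ be the automorphic Green's function denoted $G_{\beta,-m}$ in \cite{BK}. The Siegel theta function of $z$ has the components
\[
\Theta_\beta(\tau,z)=\sum_{\lambda\in\beta+L}e\big(\tau P_z(\lambda)-\bar\tau R_z(\lambda)\big).
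\]

\begin{theorem*}
(See Corollary \ref{cor:green}.) Let $n\geq 3$. For finitely many general points $z_i\in\calD$ and $b_i\in\C$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\sum b_i\Theta_\beta(\tau,z_i)=0$ for all $\beta$ and $\tau$.
\item[(b)] $\sum b_i\log\|\Psi(z_i)\|=0$ for every Borcherds product $\Psi$.
\item[(c)] $\sum b_iG_{\beta,m}(z_i)=o(m^{(n-2)/4})$ as $m\to\infty$, for all $\beta$.
\end{enumerate}
\end{theorem*}

Only the implications starting from (a) are formal. The main theorem of the paper, Theorem \ref{thm:main}, says more: the conclusion (a) survives if the values in (c) are altered by the contributions of finitely many non-archimedean places. This has the following arithmetic consequence.

Let $n\geq2$, let $L$ be maximal, and let $\calM$ be the integral model of the associated Shimura variety, with Heegner divisors $\calZ(m)$ of index $(0,m)$. Let $x\in\calM(\calO_\K)$ be a point over the integers of a number field whose complex conjugates $z_\sigma$ are general. For a finite set of primes $S$ put
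\begin{equation}\label{eq:defI}
I_x^S(m)=\frac{1}{[\K:\Q]}\sum_{p\notin S}\sum_{\frakp\mid p}i_\frakp(x,\calZ(m))\log\norm\frakp,\qquad
\Theta_x(\tau)=\frac{1}{[\K:\Q]}\sum_{\sigma:\K\to\C}\Theta_0(\tau,z_\sigma),
\end{equation}
where $i_\frakp$ is the local intersection multiplicity. The first quantity depends only on the reductions of $x$ modulo prime powers, the second only on its periods.

\begin{theorem*}
(See Theorem \ref{thm:arith} and Corollary \ref{cor:torelli}.) Let $x_i$ be finitely many such points and $b_i\in\R$. If $\sum b_iI^S_{x_i}(m)=o(m^{(n-2)/4})$ for some $S$, then $\sum b_i\Theta_{x_i}=0$.

In particular, given $x$, only finitely many such points $y$, over all number fields, satisfy $I_y^S=I_x^S$ for some $S$.
\end{theorem*}

As $\Theta_x\neq0$, the case of a single point gives a new proof of the main theorem of \cite{SSTT}. The second assertion is a Torelli theorem with finite fibres, in which the periods are replaced by reductions. A related support problem for Hilbert class polynomials is studied in \cite{CD}. Our result has two limitations. We do not prove that $y=x$ in general, because this would require excluding isospectral points. And we do not treat points with bad reduction.

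The idea of the proof is as follows. The generating series $\calG(\tau)$ of the values of the Green's functions is not modular. Ehlen and Sankaran \cite{ES} showed that it becomes modular of weight $\kappa$ when the generating series of Kudla's Green's functions is subtracted. We replace $\bar\tau$ by an independent variable $w$ in the lower half plane, as is done for false theta functions in \cite{BN}. Formally, the translate of $\calG$ by $\gamma\in\Sl_2(\Z)$ then becomes the value at the cusp $\gamma^{-1}\infty$ of a primitive of $\theta(\tau,w)\,dw/(w-\tau)$, where $\theta(\tau,\bar\tau)=\Theta(\tau)$. This resembles the behaviour of Zagier's quantum modular forms \cite{Za}. An average over many cusps should therefore recover the boundary values of the primitive, and hence $\Theta$.

The difficulty is that $z$ may be extremely close to Heegner divisors, so that $\calG$ need not even converge. We show that, at suitably chosen scales, the vectors responsible for this contribute a bounded number of definite theta series of small level. The average is designed to annihilate these. The same argument disposes of the primes in $S$.

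Section \ref{sect:weil} introduces the average, and section \ref{sect:theta} applies it to Siegel theta functions. The theorems are proved in section \ref{sect:green}. In section \ref{sect:examples} we derive \eqref{eq:example} and discuss abelian surfaces.

\section{The Weil representation and an average over cusps}\label{sect:weil}

We write $\tau=u+iv$ for a variable in the upper half plane $\H$, and $e(x)=e^{2\pi ix}$. Half-integral powers are formed with the principal branch of the square root.

Let $(\Lambda,Q)$ be an even lattice of signature $(b^+,b^-)$ and rank $k$, with bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$. Put $\det\Lambda=|\Lambda'/\Lambda|$, so that $2\det(\Lambda)Q$ is integral on $\Lambda'$. Let $\rho_\Lambda$ be the Weil representation of $\Mp_2(\Z)$ on $\C[\Lambda'/\Lambda]=\bigoplus\C\frake_\beta$, as in \cite{Bo1}. For $\gamma=\kabcd\in\Sl_2(\Z)$ we write $\rho_\Lambda(\gamma)$ for its value at $(\gamma,\sqrt{c\tau+d})$. If $c>0$, Shintani's formula (\cite{Sh}, \cite{Br} Proposition 1.1) gives the coefficient of $\frake_\beta$ in $\rho_\Lambda(\gamma)\frake_\mu$ as
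\[
\rho_{\beta\mu}(\gamma)=\frac{\sqrt{i}^{\,b^--b^+}}{c^{k/2}\sqrt{\det\Lambda}}\sum_{x\in\Lambda/c\Lambda}e\!\left(\frac{aQ(\beta+x)-(\mu,\beta+x)+dQ(\mu)}{c}\right).
\]

\begin{lemma}\label{lem:shintani}
Let $c=\ell^2$ with a prime $\ell\nmid2\det\Lambda$, and let $\bar c$ be an inverse of $c$ modulo $2\det\Lambda$. Then
\[
\rho_{\beta\mu}(\gamma)=\frac{\sqrt{i}^{\,b^--b^+}}{\sqrt{\det\Lambda}}\;e\Big(\bar c\,\big(aQ(\beta)-(\beta,\mu)+dQ(\mu)\big)\Big).
\]
\end{lemma}

\begin{proof}
Use the representatives $c\bar c\beta$ and $c\bar c\mu$. Modulo $\Z$ the exponent in Shintani's formula becomes $\bar c(aQ(\beta)-(\beta,\mu)+dQ(\mu))+aQ(x)/c$. Writing $x=x_1+\ell x_2$ and summing over $x_2$ first, we find $\sum_xe(aQ(x)/\ell^2)=\ell^k$.
\end{proof}

From now on $L$ is an even lattice of signature $(n,2)$ with $n\geq2$, and $N=2\det L$. We fix a point $\tau_0=u_0+iv_0\in\H$ and a function $\psi\in C_c^\infty((0,1))$ such that
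\begin{equation}\label{eq:moments}
\int\psi(r)(\tau_0-r)^{-j/2}\,dr=0\qquad(j=0,1,\dots,n+2).
\end{equation}
Implied constants may depend on $L$, $\tau_0$, $\psi$, and on the points of $\calD$ under consideration.

Let $\ell\equiv1\pmod N$ be a large prime, and put $c=\ell^2$ and $K=\ell/N$. As $d$ runs through the integers with $d\equiv1\pmod\ell$ and $d\equiv0\pmod N$, the number $r=-d/c$ runs through a coset $\calR_\ell$ of $K^{-1}\Z$. For each $r$ choose $\gamma_r=\kabcd\in\Sl_2(\Z)$ with $N\mid a$. By Lemma \ref{lem:shintani},
\begin{equation}\label{eq:rhoconst}
\rho_L(\gamma_r)=\rho_L\kzxz{0}{-1}{1}{0}=:\rho_0
\end{equation}
for all $\ell$ and $r$. For a function $g$ on $\H$ we define the average
\[
\calL_\ell(g)=\frac1K\sum_{r\in\calR_\ell}\psi(r)\,(c\tau_0+d)^{-\kappa}g(\gamma_r\tau_0).
\]
On the support of $\psi$ we have $c\tau_0+d=c(\tau_0-r)$ and $\Im(\gamma_r\tau_0)\asymp\ell^{-4}$. So $\calL_\ell(g)\ll\ell^{-2\kappa}$ if $g$ is bounded for $v\leq1$. Moreover, there is a constant $c_0>0$ such that
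\begin{equation}\label{eq:trivial}
\calL_\ell\Big(\sum_{m>0}g(m)e(m\tau)\Big)\ll\ell^{-2\kappa}\sum_{m>0}|g(m)|\,e^{-c_0m/\ell^4}.
\end{equation}

If $\phi$ lies in a bounded subset of $C_c^\infty((0,1))$ and $x\in\R$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\Big|\frac1K\sum_{r\in\calR_\ell}\phi(r)e(-rx)\Big|\leq\sum_{j\in\Z}|\hat\phi(x+jK)|\ll_A\big(1+\dist(x,K\Z)\big)^{-A}
\end{equation}
for every $A>0$. If $\int\phi=0$ and $x\in K\Z$, the middle term is $O_A(K^{-A})$.

We first apply $\calL_\ell$ to definite theta series. Let $\calP(C)$ be the set of primes $\ell\equiv1\pmod N$ in $[C,2C]$. For large $C$ it has $\gg C/\log C$ elements.

\begin{proposition}\label{prop:definite}
Let $\Lambda$ be a positive definite even lattice of rank $k$, where $0\leq k\leq n+2$. Let $\beta\in\Lambda'$ with $NQ(\beta)\in\Z$, and put $\vartheta_{\beta+\Lambda}(\tau)=\sum_{\lambda\in\beta+\Lambda}e(Q(\lambda)\tau)$. For every $A>0$ the following estimates hold uniformly in $\Lambda$ and $\beta$.

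i) If $2\det\Lambda<C^{1/2}$, then $\calL_\ell(\vartheta_{\beta+\Lambda})\ll_AC^{-A}$ for all $\ell\in\calP(C)$.

ii) If $\det\Lambda\leq C^A$, then
\[
\sum_{\ell\in\calP(C),\ \ell\nmid\det\Lambda}|\calL_\ell(\vartheta_{\beta+\Lambda})|\ll_AC^{1/2}.
\]
\end{proposition}

\begin{proof}
The theta series of the cosets of $\Lambda$ form a modular form of weight $k/2$ for $\rho_\Lambda$. Put $\psi_k(r)=\psi(r)(\tau_0-r)^{k/2-\kappa}$, which has integral $0$ by \eqref{eq:moments}. Since $aQ(\beta)\in\Z$ and $c^{k/2-\kappa}\leq1$, Lemma \ref{lem:shintani} yields
\[
|\calL_\ell(\vartheta_{\beta+\Lambda})|\leq\sum_{\mu\in\Lambda'}\frac{e^{-2\pi v_0Q(\mu)}}{\sqrt{\det\Lambda}}\,\Big|\frac1K\sum_{r\in\calR_\ell}\psi_k(r)e(-rK\alpha)\Big|,\qquad\alpha=\bar c\,\ell NQ(\mu).
\]
By Poisson summation the weights in front of the absolute values add up to $v_0^{-k/2}\sum_{\lambda\in\Lambda}e^{-2\pi Q(\lambda)/v_0}$. This is bounded uniformly in $\Lambda$, because $Q\geq1$ on $\Lambda-\{0\}$.

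Call $\ell$ bad for $\mu$ if $0<\dist(\alpha,\Z)\leq C^{-1/2}$. By \eqref{eq:poisson} the inner average is always $O(1)$, and it is smaller than any power of $C$ unless $\ell$ is bad for $\mu$. Since $2\det(\Lambda)\alpha\in\Z$, there are no bad primes in case (i).

For (ii) suppose that $\ell$ is bad for $\mu$, and take $\alpha_0\equiv\alpha\pmod\Z$ with $0<|\alpha_0|\leq C^{-1/2}$. The number $y=\ell\alpha_0$ satisfies $y\equiv NQ(\mu)\pmod\Z$ and $0<|y|\leq2C^{1/2}$. For given $\mu$ this leaves $O(C^{1/2})$ possibilities for $y$. The prime $\ell$ divides the non-zero integer $2\det(\Lambda)y$, which has $O_A(1)$ prime factors $\geq C$. Hence only $O_A(C^{1/2})$ primes are bad for any given $\mu$, and (ii) follows.
\end{proof}

\section{Siegel theta functions}\label{sect:theta}

Let $z\in\calD$. We write $P=P_z$ and $R=R_z$, and we use the Euclidean norm $|\lambda|^2=P(\lambda)+R(\lambda)$. For $\tau\in\H$ and $\Im w<0$ put
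\[
\theta(\tau,w;z)=\sum_{\lambda\in L'}e\big(\tau P(\lambda)-wR(\lambda)\big)\frake_\lambda .
\]
For $\gamma\in\Sl_2(\Z)$ we have
\begin{equation}\label{eq:thetamod}
\theta(\gamma\tau,\gamma w;z)=(c\tau+d)^{n/2}(cw+d)\rho_L(\gamma)\theta(\tau,w;z).
\end{equation}
This is \cite{Bo1} Theorem 4.1 when $w=\bar\tau$, and the general case follows since both sides are holomorphic. The form $R$ has rank $2$. Comparing the sum with an integral, we therefore get
\begin{equation}\label{eq:count}
\sum_{\lambda\in L'}e^{-\pi v_0P(\lambda)-\pi\eps R(\lambda)}\ll\eps^{-1}\qquad(0<\eps\leq1).
\end{equation}
Consequently, for $-1\leq\Im w<0$,
\begin{equation}\label{eq:thetabound}
\theta(\tau_0,w;z)\ll|\Im w|^{-1},\qquad\partial_w\theta(\tau_0,w;z)\ll|\Im w|^{-2}.
\end{equation}
Averaging over $\calR_\ell$ improves the first bound. It is essential that the saving holds however small $\Im w$ is. Put $\delta=1/(4n+12)$.

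\begin{lemma}\label{lem:saving}
For $0<\eps\leq K^{-1/2}$ and $\phi$ in a bounded subset of $C_c^\infty((0,1))$ we have
\[
\frac1K\sum_{r\in\calR_\ell}\phi(r)\,\theta(\tau_0,r-i\eps;z)\ll K^{-\delta}\eps^{-1}.
\]
\end{lemma}

\begin{proof}
Put $H=K^\delta$ and $W(\lambda)=e^{-2\pi v_0P(\lambda)-2\pi\eps R(\lambda)}$. Call $\lambda\in L'$ resonant if $\dist(R(\lambda),K\Z)\leq H$. By \eqref{eq:poisson} and \eqref{eq:count} the other vectors contribute $O(H^{-1}\eps^{-1})$. It remains to prove the same bound for the sum of $W(\lambda)$ over the resonant vectors.

Let $J=\lfloor H^2\rfloor$, so that $J^{n+3}\leq K^{1/2}$. By Minkowski's theorem there is a non-zero $\mu\in L$ with $P(\mu)\leq J^{-2}$ and $R(\mu)\ll J^n$. As $|\mu|\gg1$ and $J$ is large, we also have $R(\mu)\gg1$.

Fix $\lambda$, and suppose that $\lambda+j\mu$ is resonant for three integers $0\leq j_1<j_2<j_3<J$. With $R_i=R(\lambda+j_i\mu)$ we have
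\[
(j_3-j_2)R_1-(j_3-j_1)R_2+(j_2-j_1)R_3=(j_2-j_1)(j_3-j_2)(j_3-j_1)R(\mu).
\]
The left hand side is within $2(j_3-j_1)H$ of $K\Z$. The right hand side is positive and $O(J^{n+3})$, hence less than $K/2$. It follows that $(j_2-j_1)(j_3-j_2)R(\mu)\leq2H$, and so $j_3-j_1\ll H$. Thus only $O(H)$ of the vectors $\lambda+j\mu$ with $0\leq j<J$ are resonant.

For these $j$ the quantity $v_0P(j\mu)+\eps R(j\mu)$ is bounded, and therefore $W(\lambda+j\mu)\ll W(\lambda)^{1/2}$. Averaging over the $J$ translations, we obtain
\[
\sum_{\lambda\text{ resonant}}W(\lambda)\ll\frac HJ\sum_{\lambda\in L'}W(\lambda)^{1/2}\ll H^{-1}\eps^{-1}.\qedhere
\]
\end{proof}

For real $t>v/2$ we have
\begin{equation}\label{eq:line}
\theta(\tau,\tau-2it;z)=\sum_{\lambda\in L'}e^{-4\pi tR(\lambda)}e(Q(\lambda)\tau)\frake_\lambda .
\end{equation}
If $Q(\lambda)\leq0$, then $|Q(\lambda)|\leq R(\lambda)$ and $|\lambda|^2\leq2R(\lambda)$. So the terms with $Q(\lambda)\leq0$ contribute $O(1)$ when $v\leq1\leq t$.

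Let $t\geq1$ and $r\in\calR_\ell\cap(0,1)$, and define $w_{r,t}$ by $\gamma_rw_{r,t}=\gamma_r\tau_0-2it$. The formula $\gamma_rw=a/c-c^{-2}(w-r)^{-1}$ gives $(w_{r,t}-r)^{-1}=(\tau_0-r)^{-1}+2itc^2$. Hence
\begin{equation}\label{eq:wrt}
w_{r,t}=r-i\eps_t+O(\eps_t^2),\qquad\eps_t=(2tc^2)^{-1}.
\end{equation}

\begin{proposition}\label{prop:indefinite}
For $\beta\in L'/L$ put
\[
\vartheta_{\beta,t}(\tau;z)=\sum_{\lambda\in\beta+L,\ Q(\lambda)>0}e^{-4\pi tR(\lambda)}e(Q(\lambda)\tau).
\]
Then $\calL_\ell(\vartheta_{\beta,t})\ll\ell^{-\delta}$, uniformly for $t\geq1$.
\end{proposition}

\begin{proof}
At the cost of an error $O(\ell^{-2\kappa})$ we may replace $\vartheta_{\beta,t}$ by the $\beta$-component of \eqref{eq:line}. By \eqref{eq:thetamod}, \eqref{eq:rhoconst}, \eqref{eq:thetabound} and \eqref{eq:wrt},
\begin{align*}
(c\tau_0+d)^{-\kappa}\theta(\gamma_r\tau_0,\gamma_r\tau_0-2it;z)&=\frac{w_{r,t}-r}{\tau_0-r}\,\rho_0\,\theta(\tau_0,w_{r,t};z)\\
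&=\frac{-i\eps_t}{\tau_0-r}\,\rho_0\,\theta(\tau_0,r-i\eps_t;z)+O(\eps_t).
\end{align*}
Now apply Lemma \ref{lem:saving} with $\phi(r)=\psi(r)/(\tau_0-r)$.
\end{proof}

\section{Values of Green's functions}\label{sect:green}

Let $D=\sum b_i[z_i]$ be a finite formal sum of general points of $\calD$ with $b_i\in\C$, and put $\deg D=\sum b_i$. Thus $R_{z_i}(\lambda)>0$ for all non-zero $\lambda\in L'$. Functions of $z$ are evaluated at $D$ by linearity.

Let $f=\sum c_f(\beta,m)e(m\tau)\frake_\beta$ be a weakly holomorphic modular form of weight $2-\kappa$ for the dual of $\rho_L$. Its regularized theta lift at a general point is
\[
\Phi(f,z)=\lim_{T\to\infty}\Big(\int_{\calF_T}f(\tau)\cdot\theta(\tau,\bar\tau;z)\,\frac{du\,dv}{v}-c_f(0,0)\log T\Big).
\]
Here the dot is the standard bilinear pairing, and $\calF_T$ is the usual fundamental domain cut off at $v=T$. Forms with integral coefficients span the space of all $f$ by \cite{MG}. For such a form, \cite{Bo1} Theorem 13.3 provides a Borcherds product $\Psi_f$ with
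\begin{equation}\label{eq:borcherds}
\Phi(f,z)=-2\log\|\Psi_f(z)\|^2+c_1\,c_f(0,0),
\end{equation}
where the constant $c_1$ depends only on the normalization of the Petersson norm.

\begin{definition}
A Green series for $D$ is a formal series
\[
\calG=\sum_{\beta\in L'/L}\ \sum_{m\in Q(\beta)+\Z,\ m\geq0}a(\beta,m)e(m\tau)\frake_\beta,\qquad a(\beta,m)=a(-\beta,m),
\]
such that $\Phi(f,D)=\sum c_f(\beta,-m)a(\beta,m)$ for all $f$. We put $a(\beta,m)=0$ for $m<0$.
\end{definition}

If $n\geq3$, then $\log\|\Psi_f\|^2=\sum_{m>0}c_f(\beta,-m)G_{\beta,m}$ by \cite{BK} (1.3). So there is a Green series with
\begin{equation}\label{eq:greenseries}
a(\beta,m)=-2G_{\beta,m}(D)\qquad(m>0).
\end{equation}

Let $E_1(x)=\int_1^\infty e^{-xt}\,dt/t$. For $m\in Q(\beta)+\Z$ of either sign, the value of Kudla's Green's function at $D$ is
\[
\xi(\beta,m,v)=\sum_ib_i\sum_{\substack{\lambda\in\beta+L,\ \lambda\neq0\\Q(\lambda)=m}}E_1\big(4\pi vR_{z_i}(\lambda)\big).
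\]
The next proposition is essentially the modularity theorem of \cite{ES}. We include a proof in the form that we need.

\begin{proposition}\label{prop:completion}
Let $\calG$ be a Green series for $D$. Then
\begin{equation}\label{eq:F}
F(\tau)=\deg(D)\log(v)\,\frake_0+\sum_{\beta,m}\big(a(\beta,m)-\xi(\beta,m,v)\big)e(m\tau)\frake_\beta
\end{equation}
is the Fourier expansion of a smooth function of weight $\kappa$ for $\rho_L$. Moreover,
\begin{equation}\label{eq:poly}
a(\beta,m)-\xi(\beta,m,1)\ll m^{\kappa+1}\qquad(m>0).
\end{equation}
\end{proposition}

\begin{proof}
Consider the equation $\partial F/\partial\bar\tau=\frac{i}{2v}\theta(\tau,\bar\tau;D)$. By \eqref{eq:thetamod} it is compatible with the action of $\Mp_2(\Z)$ in weight $\kappa$. Its translation invariant solutions have Fourier expansions of the shape \eqref{eq:F}, with some constants in place of the $a(\beta,m)$. One solution $F_1$ is obtained by taking the constants $\xi(\beta,m,1)$ for $m>0$ and $0$ for $m\leq0$. Its series converges absolutely, and $F_1=O(\log v)$ as $v\to\infty$.

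Cutting off $F_1$, we get a smooth function $F_2$ of weight $\kappa$ which equals $F_1$ for large $v$. Then $\frac{i}{2v}\theta-\partial F_2/\partial\bar\tau$ has compact support modulo $\Sl_2(\Z)$. The first cohomology of a vector bundle on the compactified modular curve vanishes once a pole of sufficiently high order is allowed at the cusp. So we can correct $F_2$ to a solution $F_0$ of weight $\kappa$ whose constants $a_0(\beta,m)$ vanish for $m\ll0$. Stokes' theorem, applied to $f\cdot F_0\,d\tau$ on $\calF_T$, gives
\[
\Phi(f,D)=\lim_{T\to\infty}\sum c_f(\beta,-m)\big(a_0(\beta,m)-\xi(\beta,m,T)\big)=\sum c_f(\beta,-m)a_0(\beta,m).
\]
Thus the Laurent series with coefficients $a-a_0$ pairs to zero with every $f$. By Serre duality (\cite{Bo2} Theorem 3.1, applied after multiplication by a power of $\Delta$) it is a weakly holomorphic modular form of weight $\kappa$. Adding it to $F_0$, we obtain $F$.

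The difference $F-F_1$ is holomorphic and has no terms with $m<0$. So $F=O(\log v)$ as $v\to\infty$, and modularity gives $F\ll v^{-\kappa-1}$ for $v\leq1$. Computing the $m$-th coefficient at $v=1/m$ shows $a(\beta,m)-\xi(\beta,m,1/m)\ll m^{\kappa+1}$ for $m\geq1$. Finally, $\sum_{Q(\lambda)=m}e^{-4\pi R_{z_i}(\lambda)/m}\ll m^\kappa$, whence $\xi(\beta,m,1/m)-\xi(\beta,m,1)\ll m^\kappa\log m$.
\end{proof}

We extend $F$ to a function of two variables by
\[
F(\tau,w)=F(\tau)+\int_{\bar\tau}^w\theta(\tau,w';D)\,\frac{dw'}{w'-\tau}\qquad(\Im w<0).
\]
It follows from \eqref{eq:thetamod} that
\begin{equation}\label{eq:Fmod}
F(\gamma\tau,\gamma w)=(c\tau+d)^\kappa\rho_L(\gamma)F(\tau,w).
\end{equation}
Fix $\beta\in L'/L$. Let $F^*(w)$ and $\theta^*(w)$ be the $\beta$-components of $\rho_0F(\tau_0,w)$ and $\rho_0\theta(\tau_0,w;D)$. Then $F^*$ is holomorphic in the lower half plane, with derivative $\theta^*(w)/(w-\tau_0)$. By \eqref{eq:thetabound} it has a distributional boundary value $F^*(\cdot-i0)$ on the real line (\cite{Ho} Theorem 3.1.11). We recover this boundary value from the holomorphic function
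\[
B(\tau)=\sum_{m>0}\big(a(\beta,m)-\xi(\beta,m,1)\big)e(m\tau).
\]

\begin{proposition}\label{prop:limit}
We have $\lim_{\ell\to\infty}\calL_\ell(B)=\langle F^*(\cdot-i0),\psi\rangle$.
\end{proposition}

\begin{proof}
By \eqref{eq:F} and \eqref{eq:line}, the $\beta$-component of $F(\tau,\tau-2i)$ equals $B(\tau)+O(1)$ for $v\leq1$. Using \eqref{eq:Fmod}, \eqref{eq:rhoconst}, \eqref{eq:wrt} and \eqref{eq:thetabound}, we obtain $\calL_\ell(B)=\Sigma(\eps_1)+o(1)$, where
\[
\Sigma(\eps)=\frac1K\sum_{r\in\calR_\ell}\psi(r)F^*(r-i\eps).
\]
Lemma \ref{lem:saving} with $\phi(r)=\psi(r)/(r-i\eps-\tau_0)$ shows that $\Sigma'(\eps)\ll K^{-\delta}\eps^{-1}$ for $\eps\leq K^{-1/2}$. Hence
\[
\Sigma(\eps_1)=\Sigma(K^{-1/2})+O(K^{-\delta}\log\ell).
\]
By \eqref{eq:thetabound} the Riemann sum $\Sigma(K^{-1/2})$ differs from $\int\psi(r)F^*(r-iK^{-1/2})\,dr$ by $O(K^{-1/2})$. The assertion follows.
\end{proof}

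\subsection{Local series}

The contribution of a finite place to the intersection numbers of a point has the following form.

\begin{definition}\label{def:local}
Let $\Lambda_1\supset\Lambda_2\supset\cdots$ be positive definite even lattices of rank at most $n+2$ with $\bigcap\Lambda_j=0$. For non-zero $\lambda\in\Lambda_1$ put $\nu(\lambda)=\max\{j;\ \lambda\in\Lambda_j\}$. Assume that there is a constant $c_2$ with
\[
\nu(a\lambda)\leq\nu(\lambda)+c_2\log(2|a|)
\]
for all such $\lambda$ and all non-zero integers $a$. Then the formal series $\sum_{j\geq1}(\vartheta_{\Lambda_j}-1)$ is called a local series.
\end{definition}

For instance, $\vartheta_\Lambda-1$ is the local series of the chain $\Lambda\supset0$. No upper bound for $\nu(\lambda)$ in terms of $Q(\lambda)$ is assumed.

We treat finite and infinite places together. A real function $\nu$ on the non-zero vectors of a Euclidean lattice $\Lambda$ of rank $k$ is called a \emph{depth function} if, for some constant $c_3$, every relation $a\lambda=\sum a_i\lambda_i$ among non-zero vectors, with at most $k$ summands and integers $0<|a|\leq Y$, $|a_i|\leq Y$, implies
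\[
\nu(\lambda)\geq\min_i\nu(\lambda_i)-c_3\log(2Y).
\]
The function $\nu$ of Definition \ref{def:local} is a depth function. So is $-\log R_z$ on $L'$ when $z$ is general, because $R_z^{1/2}$ is a seminorm.

\begin{lemma}\label{lem:cluster}
Let $\nu$ be a depth function on $\Lambda$ and let $A>0$. For $X\geq2$ let $\calB$ be the set of non-zero $\lambda\in\Lambda$ with $|\lambda|\leq X$. For $s\in\R$ let $U_s$ be the subspace spanned by the $\lambda\in\calB$ with $\nu(\lambda)\geq s$. Then there is a union $\calE$ of at most $k$ intervals of length $O(\log X)$ such that for all $s\notin\calE$ and $\lambda\in\calB$,
\[
\nu(\lambda)\geq s+A\log X\quad\text{if }\lambda\in U_s,\qquad\nu(\lambda)\leq s-A\log X\quad\text{if }\lambda\notin U_s.
\]
\end{lemma}

\begin{proof}
By Cramer's rule a vector $\lambda\in\calB\cap U_s$ satisfies a relation as above with $\lambda_i\in\calB$, $\nu(\lambda_i)\geq s$ and $Y=X^{O(1)}$. So $\nu(\lambda)\geq s-A_0\log X$ for a constant $A_0\geq 0$. The decreasing family $U_s$ has at most $k$ jumps. Let $\calE$ be the set of $s$ at distance at most $\sigma=(A+A_0)\log X$ from a jump. For $s\notin\calE$ we have $U_{s-\sigma}=U_s=U_{s+\sigma}$, which gives both inequalities.
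\end{proof}

\subsection{The uniqueness theorem}

\begin{theorem}\label{thm:main}
Let $\calG$ be a Green series for $D$, and let $\beta\in L'/L$. Assume that
\[
\sum_{m>0}a(\beta,m)e(m\tau)=g_{\rm loc}+\sum_{m>0}g(m)e(m\tau),
\]
where $g_{\rm loc}$ is a finite $\C$-linear combination of local series and $g(m)=o(m^{(n-2)/4})$. Then $\Theta_\beta(\tau,D)=0$ for all $\tau$.
\end{theorem}

\begin{proof}
We show that $\calL_\ell(B)\to0$ along a sequence of primes $\ell$. Let $X$ be large. In what follows, implied constants and exponents $O(1)$ do not depend on $X$.

\emph{Step 1: Choice of a scale.} Apply Lemma \ref{lem:cluster} with $A=2n+5$ to the function $-\log R_{z_i}$ on $L'$, for each $i$, using the norm attached to $z_i$. Apply it also to each local series occurring in $g_{\rm loc}$, using the norm $Q^{1/2}$. This produces a bounded number of pairs $(\Lambda,U)$, where $U$ is one of the spaces $U_s$.

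For such a pair let $U(Y)$ be the span of the vectors in $\Lambda\cap U$ of length at most $Y$. It increases with $Y$ and has at most $n+2$ jumps. Put $\eta=1/(8n+16)$. Trying the values $C^3=X^{(\eta/3)^j}$ for $j=0,1,2,\dots$, we find after a bounded number of steps a number $C$ with
\[
C^3\leq X\leq C^{O(1)},\qquad U(C^\eta)=U(C^3)=:U^0\quad\text{for all pairs }(\Lambda,U).
\]

Call a theta series $\vartheta_{\beta'+M}$ as in Proposition \ref{prop:definite} \emph{small} if $2\det M<C^{1/2}$. For two formal series we write $g_1\sim g_2$ if $\sum_{0<m\leq C^5}|g_1(m)-g_2(m)|=O(1)$.

\emph{Step 2: The local series.} Consider a chain $(\Lambda_j)$ occurring in $g_{\rm loc}$. For $j\in\calE$ let $M_j$ be the lattice generated by $\Lambda_j\cap\calB$. There are $O(\log C)$ such $j$, and $\det M_j\leq C^{O(1)}$. For $j\notin\calE$ we have $\Lambda_j\cap\calB=U_j\cap\calB$ by Lemma \ref{lem:cluster}. Hence
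\begin{equation}\label{eq:step2}
\sum_{j\geq1}(\vartheta_{\Lambda_j}-1)\sim\sum_{j\in\calE,\ j\geq 1}\vartheta_{M_j}+\sum_{U\neq0}\alpha_U\,\vartheta_{\Lambda_1\cap U^0},
\end{equation}
where $\alpha_U$ is the finite number of $j\geq1$ outside $\calE$ with $U_j=U$. By Hadamard's inequality $\det(\Lambda_1\cap U^0)\ll C^{2\eta(n+2)}=C^{1/4}$. So the theta series in the last sum are small.

\emph{Step 3: Kudla's Green's functions.} Consider one of the points $z=z_i$, with $\nu=-\log R$, and put $\calE^+=\calE\cap[0,\infty)$. We have
\[
E_1(4\pi R(\lambda))=\int_0^\infty\exp\big(-4\pi e^{s-\nu(\lambda)}\big)\,ds.
\]
Let $\lambda\in\calB$ and $s\notin\calE$. By Lemma \ref{lem:cluster} we have $|s-\nu(\lambda)|\geq A\log X$, and the integrand differs from the characteristic function $1_{U_s}(\lambda)$ by $O(e^{-|s-\nu(\lambda)|})$. Therefore
\begin{equation}\label{eq:E1}
E_1(4\pi R(\lambda))=\int_{\calE^+}e^{-4\pi e^sR(\lambda)}\,ds+\sum_{U\neq0}\alpha_U1_U(\lambda)+O(X^{-A}),
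\end{equation}
where now $\alpha_U$ is the finite measure of the set of $s\geq0$ outside $\calE$ with $U_s=U$.

Suppose that $\alpha_U>0$. Then $U$ has a basis of vectors in $\calB$ with $R\leq X^{-A}$. In this basis the Gram matrix of $|\cdot|^2$ has entries $O(X^2)$ and determinant $\gg1$, so its least eigenvalue is $\gg X^{-2n-2}$. The Gram matrix of $R$ has entries $O(X^{-A})$. Hence $R\leq\frac14|\cdot|^2$ on $U$, that is, $Q\geq\frac12|\cdot|^2$. In particular $L\cap U^0$ is positive definite, and its determinant is $O(C^{1/4})$. The set $(\beta+L)\cap U^0$ is empty or a coset of $L\cap U^0$ in its dual, on which $NQ$ is integral. Its theta series is thus zero or small.

Sum \eqref{eq:E1} over the $\lambda\in\beta+L$ with $0<Q(\lambda)\leq C^5$ and $|\lambda|\leq C^3$. The total error is $O(X^{n+2-A})$. A vector with $Q(\lambda)\leq C^5$ and $|\lambda|>C^3$ has $R(\lambda)>\frac14|\lambda|^2$. Such vectors lie in none of the spaces $U$ with $\alpha_U>0$, and their contribution to the other terms is exponentially small. We conclude that
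\begin{equation}\label{eq:step3}
\sum_{\substack{\lambda\in\beta+L\\Q(\lambda)>0}}E_1(4\pi R(\lambda))\,e(Q(\lambda)\tau)\sim\int_{\calE^+}\vartheta_{\beta,e^s}\,ds+\sum_{U\neq0}\alpha_U\,\vartheta_{(\beta+L)\cap U^0}.
\end{equation}

\emph{Step 4: Bounding the coefficients.} By the hypothesis, \eqref{eq:step2} and \eqref{eq:step3},
\[
B\sim B_1+B_2+B_3+B_4.
\]
Here $B_1=\sum g(m)e(m\tau)$. The series $B_2$ and $B_3$ are linear combinations, with bounded coefficients, of the $\vartheta_{M_j}$ and of the integrals in \eqref{eq:step3}, respectively. Finally $B_4$ is a linear combination of a bounded number of small theta series.

We have no bound for the numbers $\alpha_U$. However, by \eqref{eq:poly} the Fourier coefficients of $B$, $B_1$, $B_2$, $B_3$ with $0<m\leq C^5$ are at most $C^{O(1)}$. So the same holds for $B_4$. In this range the small theta series have integral coefficients of size $C^{O(1)}$. Choose a maximal subfamily of them whose coefficient vectors in this range are linearly independent, and express $B_4$ in terms of it. A non-zero minor has absolute value at least $1$. By Cramer's rule we may therefore assume that the coefficients of the linear combination $B_4$ are at most $C^{O(1)}$.

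\emph{Step 5: Averaging.} Let $\ell\in\calP(C)$. All five series now have $m$-th coefficient at most $(Cm)^{O(1)}$ for every $m>0$. By \eqref{eq:trivial} the terms with $m>C^5$ are negligible. So are the constant terms, by Proposition \ref{prop:definite} (i) with $k=0$. Thus
\[
\calL_\ell(B)=\calL_\ell(B_1)+\calL_\ell(B_2)+\calL_\ell(B_3)+\calL_\ell(B_4)+o(1)\qquad(X\to\infty).
\]
Since $(n-2)/4=\kappa/2-1$, the estimate \eqref{eq:trivial} gives $\calL_\ell(B_1)=o(1)$. Proposition \ref{prop:indefinite} gives $\calL_\ell(B_3)\ll C^{-\delta}\log C$. Proposition \ref{prop:definite} (i) gives $\calL_\ell(B_4)=o(1)$.

The lattices $M_j$ do not depend on $\ell$, and only $O(\log C)$ primes of $\calP(C)$ divide one of their determinants. By Proposition \ref{prop:definite} (ii), one of the remaining primes satisfies $\calL_\ell(B_2)\ll C^{-1/2}(\log C)^2$. Letting $X\to\infty$, we obtain a sequence of primes along which $\calL_\ell(B)\to0$.

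\emph{Step 6: Conclusion.} By Proposition \ref{prop:limit} the distribution $F^*(\cdot-i0)$ annihilates every $\psi\in C_c^\infty((0,1))$ satisfying \eqref{eq:moments}. On $(0,1)$ it is therefore a linear combination of the functions $(\tau_0-r)^{-j/2}$. A holomorphic function of moderate growth is determined by its boundary value on an interval (\cite{Ho} Theorem 3.1.15). Hence $F^*(w)=\sum_{j=0}^{n+2}x_j(\tau_0-w)^{-j/2}$ with $x_j\in\C$, and
\[
\theta^*(w)=(w-\tau_0)\frac{dF^*}{dw}=-\sum_{j=1}^{n+2}\frac j2\,x_j(\tau_0-w)^{-j/2}.
\]
The right hand side tends to $0$ along horizontal lines, whereas the left hand side is almost periodic on them. So $\theta^*=0$. By \eqref{eq:thetamod} this means that the $\beta$-component of $\theta(-1/\tau_0,-1/w;D)$ vanishes for all $w$. As $\tau_0$ was arbitrary, the theorem is proved.
\end{proof}

\begin{corollary}\label{cor:green}
Let $n\geq3$. The following are equivalent: (a) $\Theta_\beta(\tau,D)=0$ for all $\beta$ and $\tau$; (b) $\log\|\Psi_f\|$ vanishes at $D$ for every Borcherds product $\Psi_f$; (c) $G_{\beta,m}(D)=o(m^{(n-2)/4})$ for all $\beta$. If they hold, then $G_{\beta,m}(D)=0$ for all $\beta$ and $m$.
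\end{corollary}

\begin{proof}
Condition (a) says that for all $\beta$, $m$ and $R$ we have
\[
\sum_ib_i\,\#\{\lambda\in\beta+L;\ Q(\lambda)=m,\ R_{z_i}(\lambda)=R\}=0.
\]
In particular $\deg D=0$. Up to normalizing constants, $G_{\beta,m}(z)$ is the constant Laurent coefficient of a series $\Phi_{\beta,-m}(z,s)$ whose terms depend only on $s$, $m$ and $R_z(\lambda)$, see \cite{BK} (4.1). So (a) implies $G_{\beta,m}(D)=0$, and hence (b) and (c).

If (b) holds, then by \eqref{eq:borcherds} the constant $c_1\deg(D)\frake_0$ is a Green series for $D$. If (c) holds, we use \eqref{eq:greenseries}. In either case Theorem \ref{thm:main} gives (a).
\end{proof}

After raising the level, the theta functions satisfy no relations at all.

\begin{corollary}
Let $z_1,\dots,z_h\in\calD$ be distinct general points. For every sufficiently large integer $M$, the vectors $(\log\|\Psi(z_i)\|)_i$, where $\Psi$ runs through the Borcherds products of the lattice $ML$, span $\R^h$.
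\end{corollary}

\begin{proof}
Choose $\lambda\in L$ such that the numbers $R_{z_i}(\lambda)$ are distinct. As $M\to\infty$, the theta function of the coset $\lambda+ML$ at $z_i$ converges to $e(Q(\lambda)\tau)e^{-4\pi vR_{z_i}(\lambda)}$. These limits are linearly independent, so the theta functions are linearly independent for large $M$. The implication from (b) to (a), whose proof works for all $n\geq2$, gives the claim.
\end{proof}

\subsection{Intersection numbers with Heegner divisors}

Now assume that $L$ is maximal. Let $\calM$ be the integral model over $\Z$ of the GSpin Shimura variety of $L$, constructed in \cite{AGHM} Section 4. Its complex points form a connected quotient of $\calD$ by an arithmetic group. It carries a metrized line bundle $\omega$ of modular forms of weight $1$ and special divisors $\calZ(m,\beta)$. We write $\calZ(m)=\calZ(m,0)$. By a \emph{general integral point} we mean a point $x\in\calM(\calO_\K)$, for some number field $\K$, whose generic fibre lies on no special divisor. Its complex conjugates are represented by general points $z_\sigma\in\calD$. We put $D_x=[\K:\Q]^{-1}\sum_\sigma[z_\sigma]$ and use the notation \eqref{eq:defI}.

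We need two facts about $\calM$. The first is \cite{HM} Theorem A. If $f$ has integral coefficients, then after replacing $f$ by a positive multiple there is a rational section of $\omega^{c_f(0,0)}$ on $\calM$ whose divisor is $\sum_{m>0}c_f(\beta,-m)\calZ(m,\beta)$ and whose norm is $e^{-\Phi(f,\cdot)/2}$.

The second is the description of the local multiplicities (\cite{AGHM} Sections 4.3--4.5, \cite{SSTT} Section 7). Let $\frakp$ be a prime of $\K$ above $p$, and let $\calO$ be the completed maximal unramified extension of $\calO_{\K,\frakp}$. Then
\begin{equation}\label{eq:localmult}
i_\frakp(x,\calZ(m))=\sum_{j\geq1}\#\{\lambda\in\Lambda_j;\ Q(\lambda)=m\},
\end{equation}
where $\Lambda_j$ is the lattice of special endomorphisms of $x$ over $\calO/\frakp^j$. The lattice $\Lambda_1$ is even, positive definite and of rank at most $n+2$. It consists of endomorphisms of the special fibre of an abelian scheme over $\calO$, namely the Kuga--Satake scheme of a lattice which contains $L$ and is self-dual at $p$. The sublattice $\Lambda_j$ consists of the elements that lift to $\calO/\frakp^j$. Since $x$ is general, $\bigcap\Lambda_j=0$.

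\begin{lemma}\label{lem:local}
The series $\sum_{m>0}i_\frakp(x,\calZ(m))e(m\tau)$ is a finite sum of local series.
\end{lemma}

\begin{proof}
Let $\frakp^{j_0}\calO=p^2\calO$. This ideal has topologically nilpotent divided powers. By the theorems of Serre--Tate and Grothendieck--Messing \cite{Me}, an element $\lambda\in\Lambda_{j_0}$ lifts to $\calO/\frakp^j$, where $j\geq j_0$, if and only if its crystalline realization preserves the Hodge filtration modulo $\frakp^j$. So there is an additive map $o$ from $\Lambda_{j_0}$ to a free $\calO$-module with $\nu(\lambda)=\ord_\frakp o(\lambda)$. Hence $\nu(a\lambda)=\nu(\lambda)+\ord_\frakp(a)$ on $\Lambda_{j_0}$, and the chain $\Lambda_{j_0}\supset\Lambda_{j_0+1}\supset\cdots$ defines a local series. Each of the finitely many remaining terms $\vartheta_{\Lambda_j}-1$ of \eqref{eq:localmult} is a local series as well.
\end{proof}

\begin{theorem}\label{thm:arith}
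Let $x_i$ be finitely many general integral points, let $b_i\in\R$, and let $S$ be a finite set of primes. If
\[
\sum_ib_iI^S_{x_i}(m)=o(m^{(n-2)/4})\qquad(m\to\infty),
\]
then $\sum_ib_i\Theta_{x_i}=0$.
\end{theorem}

\begin{proof}
For a general integral point $x$ put $I_x(\beta,m)=[\K:\Q]^{-1}\sum_\frakp i_\frakp(x,\calZ(m,\beta))\log\norm\frakp$, and let $h_\omega(x)$ be its height. Computing the height by means of the section of \cite{HM}, we get
\[
c_f(0,0)\,h_\omega(x)=\sum_{\beta,\ m>0}c_f(\beta,-m)I_x(\beta,m)+\frac12\Phi(f,D_x).
\]
By linearity this holds for all $f$. So $D_x$ has a Green series with $a(\beta,m)=-2I_x(\beta,m)$ for $m>0$. By Lemma \ref{lem:local} the generating series of $I_x(0,m)-I_x^S(m)$ is a finite linear combination of local series. Now apply Theorem \ref{thm:main} to $D=\sum b_iD_{x_i}$ and $\beta=0$.
\end{proof}

\begin{corollary}\label{cor:torelli}
Let $x_i$ be finitely many general integral points. There is a finite subset of $\calM(\overline\Q)$ which contains the generic fibre of every general integral point $y$ such that
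\[
I_y^S(m)=\sum_ib_iI_{x_i}^S(m)+o(m^{(n-2)/4})
\]
for some finite set $S$ and some $b_i\in\R$.
\end{corollary}

\begin{proof}
We use Kneser's argument for isospectral flat tori (see \cite{Wo}). Let $\Sigma\subset(0,\infty)$ be the set of values taken on $L-\{0\}$ by the forms $P_z+R_z$, where $z$ runs through the conjugates of the $x_i$. It is closed and discrete in $\R$. By Theorem \ref{thm:arith} we have $\Theta_y=\sum b_i\Theta_{x_i}$. For $\tau=iv$ the left hand side is a series in the functions $e^{-2\pi v(P_z+R_z)(\lambda)}$ with positive coefficients. So for every conjugate $z$ of $y$, the form $P_z+R_z$ maps $L-\{0\}$ into $\Sigma$.

By Mahler's compactness criterion, the points $z$ with this property are equivalent under $\Orth(L)$ to points of a fixed compact subset of $\calD$. On this subset the values of $P_z+R_z$ at the vectors of a basis of $L$ and at their pairwise sums are bounded. They lie in $\Sigma$, so only finitely many forms $P_z+R_z$ occur. The form determines $z$.
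\end{proof}

\section{Examples}\label{sect:examples}

{\bf 1. } Let $L$ be the lattice of integral $2\times2$ matrices with $Q=\det$, so that $n=2$. Then $\calM$ classifies pairs of elliptic curves, and $\calZ(m)$ classifies isogenies of degree $m$ between them (see \cite{GK}). A pair $x$ with integral invariants $j_1,j_2$ is general if the two curves are not isogenous over $\overline\Q$, and then $i_\frakp(x,\calZ(m))=2\ord_\frakp\varphi_m(j_1,j_2)$. For the point $z=(z_1,z_2)\in\H^2$ we have
\[
R_z\kabcd=\frac{|cz_1z_2+dz_1-az_2-b|^2}{4\Im(z_1)\Im(z_2)}.
\]
For matrices of rank $1$ the numerator is a product of a factor depending on $z_1$ and a factor depending on $z_2$. This gives
\begin{equation}\label{eq:eis}
\sum_{\lambda\neq0,\ Q(\lambda)=0}R_z(\lambda)^{-s}=2\cdot4^s\zeta(2s)E(z_1,s)E(z_2,s),
\end{equation}
where $E(\tau,s)=\frac12\sum_{\gcd(c,d)=1}v^s|c\tau+d|^{-2s}$. The left hand side is determined by $\Theta_0(\tau,z)$.

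Now let $j,j',j_0\in\Z$ satisfy the hypothesis of \eqref{eq:example}, and let $z_1,z_1'\in\H$ correspond to $j,j'$. The points $(j,j_0)$ and $(j',j_0)$ have the same numbers $I^S(m)$ for large $m$. By Theorem \ref{thm:arith} and \eqref{eq:eis} we get $E(z_1,s)=E(z_1',s)$. A positive definite binary form is determined up to $\operatorname{GL}_2(\Z)$-equivalence by its representation numbers. Hence $j'$ is equal to $j$ or to its complex conjugate. As $j$ is real, this proves \eqref{eq:example}.

\bigskip

{\bf 2. } Let $L=\Z^5$ with $Q=x_5^2-x_1x_2-x_3x_4$, the lattice of the first example of \cite{BK}. Then $n=3$, and away from the prime $2$ the stack $\calM$ is the moduli stack of principally polarized abelian surfaces. The divisor $\calZ(m)$ is supported on Humbert surfaces. The special endomorphisms are the Rosati-symmetric endomorphisms $\lambda$ of trace $0$, with $\lambda^2=Q(\lambda)$ (see \cite{KR}).

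Let $A$ be a principally polarized abelian surface over $\overline\Q$ with endomorphism ring $\Z$ and potentially good reduction everywhere. Let $A'$ be another one, and take a number field over which both have good reduction. By Corollary \ref{cor:torelli}, apart from finitely many $A'$, the difference $I_A^S(m)-I_{A'}^S(m)$ is not $o(m^{1/4})$ for any $S$. In particular there are infinitely many primes $\frakp$ such that, modulo some power of $\frakp$, the lattices of special endomorphisms of $A$ and $A'$ are not isometric.

\end{document}
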